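\documentclass[runningheads,a4paper]{llncs}

\usepackage{amsmath,amssymb}
\usepackage{algorithm}
\usepackage{algorithmic}
\newcommand{\myparagraph}[1]{\par\smallskip\par\noindent{\bf{}#1:~}}
\newcommand{\alg}[1]{\mbox{\sf #1}}
\newcommand{\reach}{\mathrm{reach}}

\begin{document}

\mainmatter

\title{An Almost Single-Exponential Algorithm for Directed Subset Feedback Vertex Set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Directed Subset Feedback Vertex Set}
\institute{}

\maketitle

\begin{abstract}
In {\sc Directed Subset Feedback Vertex Set (DSFVS)}, the input is a digraph $G=(V,E)$, a set $S\subseteq V$ and a parameter $k$. The goal is to delete at most $k$ vertices so that no directed cycle passes through $S$. The fastest known algorithm, due to Chu et al.\ [2026], takes time $O^*(k^{O(k^2)})$. It has been open whether the problem can be solved within the $O^*(k^{O(k)})$ bound that has been known since 2008 for the special case $S=V$.

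We show that it can, and that the dependence on $k$ is in fact almost single-exponential: we give a deterministic $O^*(2^{O(k\log^* k)})$ time algorithm for {\sc DSFVS}. The algorithm uses no shadow removal. It assembles a solution from disjoint pieces, and finds each piece at a cost that depends only on the size of that piece.
\end{abstract}

\section{Introduction}

Breaking the cycles of a digraph is a basic step in deadlock resolution and in the analysis of circuits and programs. Often only the cycles through certain critical vertices have to be broken (see, e.g., \cite{even}). Given a digraph $G=(V,E)$, a set $S\subseteq V$ of {\em special} vertices and a parameter $k$, {\sc Directed Subset Feedback Vertex Set (DSFVS)} asks for a set of at most $k$ vertices that meets every directed cycle containing a special vertex. The case $S=V$ is {\sc Directed Feedback Vertex Set (DFVS)}.

We measure running times by their dependence on $k$, writing $O^*(f(k))$ for $f(k)$ times a polynomial in the input size. Logarithms are binary, and $\log^* N$ is the number of times that $\log$ must be applied to $N$ to get a value of at most~$1$.

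\myparagraph{Related Work}Chen et al.\ \cite{dfvs} solved {\sc DFVS} in time $O^*(4^kk!)$. Their algorithm combines iterative compression \cite{reed} with important separators \cite{marx,chenliulu}, and the factor $k!$ comes from trying all orders of the vertices of a previous solution. Later published algorithms improve the polynomial factor \cite{linear} and the factor $4^k$ \cite{xiong}, but keep the $k!$. In undirected graphs, {\sc Subset Feedback Vertex Set} can be solved in time $O^*(4^k)$ \cite{iwata}.

Chitnis et al.\ \cite{dsfvs} proved that {\sc DSFVS} is fixed-parameter tractable, with running time $O^*(2^{O(k^3)})$. They rely on {\em shadow removal} \cite{multicut}, which samples a set covering the vertices that the solution separates from the terminals, and they apply it repeatedly as the solution grows. Kim et al.\ \cite{weighted} handled the weighted problem by flow-augmentation. Recently, Chu et al.\ \cite{chu} lowered the cost of one round of shadow removal to $k^{O(k)}$, and obtained an $O^*(k^{O(k^2)})$ time algorithm for {\sc DSFVS}. To our knowledge this is the best bound to date. It leaves a factor of $k$ between the exponents for {\sc DSFVS} and {\sc DFVS}.

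\myparagraph{Contribution}We close this gap and go below $k^{O(k)}$, by solving {\sc DSFVS} deterministically in time $O^*(2^{O(k\log^* k)})$ (Theorem~\ref{thm:main}). There are two parts to the proof. In Section~\ref{sec:last}, we show how to remove a last strongly connected component of the solution, together with everything that it reaches, with $2^{O(j)}$ branches, where $j$ is the number of solution arcs involved. In Section~\ref{sec:all}, we show how to find a suitable order of the components with $2^{O(k\log^* k)}$ branches. We do not obtain a bound of $O^*(2^{O(k)})$ for {\sc DSFVS}; the factor $\log^* k$ arises only in the second part.

\myparagraph{Techniques}Our approach resembles the method of Shachnai and Zehavi \cite{sz} for fixed cardinality graph partitioning. They split a solution into connected pieces, and list the candidates for a piece at a cost that is exponential only in its own size. They then observe that any {\em disjoint} candidates can be combined, because the interaction between candidates can only help. In our setting of directed cycles, a piece is grown from a set of vertices reachable from a seed, and its size is the number of terminals and solution arcs in that set. Disjoint pieces can again be combined freely (Lemma~\ref{lem:pieces}). The seed of a large piece is paid for by the size of the piece, a small piece needs no chosen seed, and inside each piece we recurse.

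A second idea of \cite{sz} is to use randomized separation while asking that only a few of the relevant vertices get the right color. A loosely similar device replaces shadow removal here. We do not try to cover the shadow. Instead, we expose the colors of $O(j)$ vertices, selected one at a time by minimum cut computations, and these reveal enough special vertices to cut off the part of the shadow that matters.

Several ingredients are borrowed. Eliminating the last component first is from \cite{dfvs,dsfvs}. Attaching an auxiliary sink in order to locate reachable vertices is from \cite{dsfvs,antiisolation}. Branching on an important separator of a vertex that cannot reach the terminals is used in \cite{neogi}. The potential in Lemma~\ref{lem:findsink} adapts the one of \cite{chenliulu}.

\myparagraph{Notation}We work with digraphs whose arcs are either {\em soft} (deletable) or {\em hard}. For a digraph $H$ and $U\subseteq V(H)$, let $\delta_H(U)$ be the set of arcs of $H$ leaving $U$. Let $d_H(U)=|\delta_H(U)|$ if all of these arcs are soft, and $d_H(U)=\infty$ otherwise. The function $d_H$ is submodular. An {\em $(I,B)$-cut} is a set $U$ with $I\subseteq U\subseteq V(H)\setminus B$, and $\lambda_H(I,B)$ is the minimum of $d_H(U)$ over all $(I,B)$-cuts ($\infty$ if there is none). If $\lambda_H(I,B)$ is finite, then by submodularity there are a unique smallest and a unique largest minimum $(I,B)$-cut. An {\em $S$-cycle} is a directed cycle containing a vertex of $S$. Every vertex reaches itself.

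\section{Simplifying {\sc DSFVS}}\label{sec:simple}

In Section~\ref{sec:pieces} we pass to a compression problem, and show that it suffices to cover its terminals by disjoint pieces. In Section~\ref{sec:advice} we fix the way in which our procedures branch.

\subsection{From {\sc DSFVS} to Disjoint Pieces}\label{sec:pieces}

An instance $(D_0,S,T,k)$ of {\sc Compression} consists of a digraph $D_0$ with soft and hard arcs, a set $S$ of special vertices, and a nonempty set $T$ of at most $k+1$ {\em terminals}, such that $S\cap T=\emptyset$ and every $S$-cycle contains a terminal. A {\em solution} is a set of at most $k$ soft arcs that meets every $S$-cycle. We will solve {\sc DSFVS} by solving at most $|V|$ such instances (see Section~\ref{sec:alg}).

From now on, $D$ denotes an induced subgraph of $D_0$. When working in $D$, we write $S$ and $T$ for $S\cap V(D)$ and $T\cap V(D)$. Every $S$-cycle of $D$ still contains a terminal.

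\begin{definition}
A {\em piece} of $D$ is a pair $(V',Y)$, where $V'\subseteq V(D)$ and $Y$ is a set of soft arcs of $D$, such that $\delta_D(V')\subseteq Y$ and $D[V']-Y$ has no $S$-cycle.
\end{definition}

The next lemma shows that disjointness is all that is needed to combine pieces.

\begin{lemma}\label{lem:pieces}
Let $(V_1,Y_1)$ be a piece of $D$.
\begin{enumerate}
\item If $(V_2,Y_2)$ is a piece of $D-V_1$, then $(V_1\cup V_2,Y_1\cup Y_2)$ is a piece of $D$.
\item If $T\subseteq V_1$, then $D-Y_1$ has no $S$-cycle.
\end{enumerate}
\end{lemma}

\begin{proof}
No arc of $D-Y_1$ leaves $V_1$. Hence, a cycle of $D-Y_1$ that meets $V_1$ lies inside $V_1$, and is not an $S$-cycle. This gives the second claim, since every $S$-cycle meets $T$. It also shows that an $S$-cycle of $D[V_1\cup V_2]-(Y_1\cup Y_2)$ would lie inside $V_2$, which is impossible. Finally, an arc leaving $V_1\cup V_2$ belongs to $\delta_D(V_1)$ or to $\delta_{D-V_1}(V_2)$, and thus to $Y_1\cup Y_2$.\qed
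\end{proof}

For the analysis, suppose that the instance has a solution $X$, and fix it once and for all. For a vertex set $U$, let $x(U)$ be the number of arcs of $X$ whose tail is in $U$. Thus, $x$ is additive over disjoint sets, and $x(V(D_0))\leq k$.

We say that $R\subseteq V(D)$ is {\em closed} in $D$ if $\delta_D(R)\subseteq X$. In this case $d_D(R)\leq x(R)$, and $R\setminus V'$ is closed in $D-V'$ for every $V'$. Let $\reach_D(A)$ be the set of vertices reachable from $A$ in $D-X$. This set is closed in $D$, and each of its vertices is reachable from $A$ by a path inside the set.

\begin{definition}
A piece $(V',Y)$ {\em covers} a set $R$ if $R\subseteq V'$, $V'\cap T=R\cap T$, and $|Y|\leq x(R)$.
\end{definition}

By Lemma~\ref{lem:pieces}, a piece of $D_0$ that covers $\reach_{D_0}(T)$ yields a solution.

\subsection{Branching with Advice}\label{sec:advice}

Our procedures are deterministic, but they read bits from an {\em advice} string. We will show that some short string leads to a solution, and then try all short strings. To {\em read the color} of a vertex means to read one bit, interpreted as {\em red} or {\em blue}. The same vertex may be asked about more than once. Every choice that is not read from the advice is made by a fixed rule.

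We need the standard bound on important cuts \cite{marx,chenliulu} (see \cite[Chapter 8]{book} for the directed version), in the following form.

\begin{lemma}[\cite{marx,chenliulu,book}]\label{lem:important}
Given a digraph $H$, disjoint sets $I,B\subseteq V(H)$ and an integer $j\geq 0$, one can compute in time $O^*(4^j)$ a list of at most $4^j$ $(I,B)$-cuts $U$, each with $d_H(U)\leq j$, that has the following property. If $U_0$ is an $(I,B)$-cut, $d_H(U_0)\leq j$, and every vertex of $U_0$ is reachable from $I$ in $H[U_0]$, then $U_0$ is contained in a set of the list.
\end{lemma}

To obtain this form, replace each hard arc by $j+1$ parallel arcs. For each important arc cut of size at most $j$ between $I$ and $B$, list the set of vertices that remain reachable from $I$ after its deletion.

Let \alg{Cover}$(H,I,B)$ be the procedure that reads an integer $j$ in unary ($j+1$ bits), reads a position in the above list ($2j$ bits), and returns the set in that position. Lemma~\ref{lem:important} gives the following.

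\begin{lemma}\label{lem:cover}
Let $U_0$ be an $(I,B)$-cut with $d_H(U_0)<\infty$, all of whose vertices are reachable from $I$ in $H[U_0]$. For some advice of $3d_H(U_0)+1$ bits, \alg{Cover}$(H,I,B)$ returns an $(I,B)$-cut $U\supseteq U_0$ with $d_H(U)\leq d_H(U_0)$.
\end{lemma}

\section{Removing a Last Component with $O(k)$ Bits}\label{sec:last}

In this section we cover a closed set in which no special vertex can get back to a terminal. The main example is the set reachable from the last strongly connected component of $D-X$ that contains a terminal.

\begin{definition}
A pair $(R,I)$ with $I\subseteq R\subseteq V(D)$ is {\em ready} in $D$ if
\begin{enumerate}
\item $R$ is closed in $D$,
\item every vertex of $R$ is reachable from $I$ in $D[R]$, and
\item no vertex of $R\cap S$ reaches a terminal in $D-X$.
\end{enumerate}
\end{definition}

The procedures know $I$ and $R\cap T$, but not $R$. In Section~\ref{sec:sink} we cut the special vertices of $R$ off from the terminals. In Section~\ref{sec:finish} we complete the piece.

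\subsection{A Procedure for the Special Vertices}\label{sec:sink}

Procedure \alg{FindSink} (see the pseudocode below) grows a set $W$ that contains no terminal. Whenever it finds a special vertex of $R$ outside $W$, it extends $W$ by an important cut around that vertex.

The difficulty is to find these vertices cheaply, as there may be many special vertices and only a few of them in $R$. The procedure keeps a set $U$ of sources, a set $M$ of special vertices known to be outside $R$, and a copy $H$ of $D$ from which it discards arcs. It asks about a special vertex only if the answer ``blue'' would increase the flow from $U$ to $M$. If there is no such vertex, it asks about an arc of the largest minimum cut. Note that $W$ is never removed from $H$; it affects the search only through the set $P$ of remaining candidates.

\renewcommand{\thealgorithm}{}
\floatname{algorithm}{Procedure}
\begin{algorithm}[!ht]
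\caption{\alg{FindSink}($D,I$)}
\begin{algorithmic}[1]
\STATE $W\Leftarrow\emptyset$, $M\Leftarrow\emptyset$, $U\Leftarrow I$, $H\Leftarrow D$.
\LOOP
  \STATE\label{s:absorb} add to $W$ every vertex that reaches no terminal in $D-W$, and let $P\Leftarrow S\setminus W$.
  \IF{$\lambda_H(U,M\cup P)>\lambda_H(U,M)$}
    \STATE\label{s:sigma} choose $\sigma\in P$ such that $\lambda_H(U,M\cup\{\sigma\})>\lambda_H(U,M)$, and read its color.
    \STATE\label{s:sigma2} {\bf if} $\sigma$ is blue {\bf then} add $\sigma$ to $M$. {\bf else} $W\Leftarrow W\cup{}$\alg{Cover}$(D-W,\{\sigma\},T)$. {\bf end if}
  \ELSE
    \STATE\label{s:push} $U\Leftarrow$ the largest minimum $(U,M\cup P)$-cut in $H$.
    \STATE\label{s:exit} {\bf if} $\delta_H(U)=\emptyset$ {\bf then return} $W$. {\bf end if}
    \STATE\label{s:arc} choose an arc $(u,v)\in\delta_H(U)$, and read the color of $v$.
    \STATE\label{s:arc2} {\bf if} $v$ is blue {\bf then} delete $(u,v)$ from $H$. {\bf else} add $v$ to $U$. {\bf end if}
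  \ENDIF
\ENDLOOP
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:findsink}
Let $(R,I)$ be ready in $D$. For some advice of at most $10x(R)$ bits, \alg{FindSink}$(D,I)$ returns a set $W$ such that
\[
W\cap T=\emptyset,\qquad R\cap S\subseteq W,\qquad d_D(W)+x(R\setminus W)\leq x(R).
\]
\end{lemma}

\begin{proof}
Let $j=x(R)$. We describe the advice by means of a set $Z$, which is used only in the analysis. Initially $Z=R$, and after each execution of Step~\ref{s:push} we replace $Z$ by $Z\cup U$. A vertex is declared red iff it currently belongs to $Z$. We maintain the following invariants.
\begin{itemize}
\item[(a)] $R\cup U\subseteq Z$, $Z\cap M=\emptyset$, $Z\cap P\subseteq R$, and $d_H(Z)\leq j$.
\item[(b)] $H$ contains every arc of $D[R]$.
\item[(c)] $W\cap T=\emptyset$ and $d_D(W)+x(R\setminus W)\leq j$.
\end{itemize}
They hold initially, since $R$ is closed. By (a), $Z$ is a $(U,M)$-cut, and so $\lambda_H(U,M)\leq d_H(Z)$. Thus, the potential
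\[
\Phi=2d_H(Z)-\lambda_H(U,M)
\]
is nonnegative. Initially it is at most $2j$. We check each step, and show that $\Phi$ never increases.

\smallskip\noindent{\em Step~\ref{s:absorb}.} The added vertices are not terminals, and every arc out of one of them ends in the new set $W$. So $d_D(W)$ does not increase, and $P$ can only shrink. Afterwards, every vertex of $P$ reaches a terminal in $D-W$.

\smallskip\noindent{\em Steps~\ref{s:sigma}--\ref{s:sigma2}.} The smallest minimum $(U,M)$-cut contains a vertex $\sigma\in P$, since otherwise it would be a $(U,M\cup P)$-cut of value $\lambda_H(U,M)$. Every minimum $(U,M)$-cut then contains $\sigma$. Hence, the vertex required in Step~\ref{s:sigma} exists.

If the chosen $\sigma$ is blue, then $\sigma\notin Z$. The invariants are preserved, and $\Phi$ drops by at least~$1$.

If $\sigma$ is red, then $\sigma\in R$ by (a). Let $U_0=\reach_{D-W}(\{\sigma\})$ and $i=d_{D-W}(U_0)$. Since $(R,I)$ is ready, $U_0\subseteq R\setminus W$ and $U_0\cap T=\emptyset$. We have $i\leq x(U_0)$ because $U_0$ is closed in $D-W$, and $i\geq 1$ because $\sigma$ reaches a terminal in $D-W$. By Lemma~\ref{lem:cover}, $3i+1\leq 4i$ bits make \alg{Cover} return a set $U'\supseteq U_0$ with $U'\cap T=\emptyset$ and $d_{D-W}(U')\leq i$. Adding $U'$ to $W$ increases $d_D(W)$ by at most $i$, and decreases $x(R\setminus W)$ by at least $i$. So (c) is preserved, and $\Phi$ is unchanged. Over the whole run, the values $i$ sum to at most $j$.

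\smallskip\noindent{\em Step~\ref{s:push}.} Let $U^+$ be the new value of $U$. Here $d_H(U^+)=\lambda_H(U,M\cup P)=\lambda_H(U,M)$. The set $Z\cap U^+$ is a $(U,M)$-cut, so $d_H(Z\cap U^+)\geq d_H(U^+)$. By submodularity,
\[
d_H(Z\cup U^+)\leq d_H(Z)+d_H(U^+)-d_H(Z\cap U^+)\leq d_H(Z).
\]
Since $U^+$ is disjoint from $M\cup P$, (a) is preserved. Also $\lambda_H(U^+,M)=\lambda_H(U,M)$, and so $\Phi$ does not increase.

\smallskip\noindent{\em Steps~\ref{s:arc}--\ref{s:arc2}.} If $v$ is blue, then $(u,v)$ is a soft arc that leaves $Z$, and $v\notin R$. Its deletion preserves (b), decreases $d_H(Z)$ by $1$, and decreases $\lambda_H(U,M)$ by at most $1$. Thus, $\Phi$ drops by at least $1$.

If $v$ is red, then adding it to $U$ preserves the invariants. As $U$ was the largest minimum cut, $\lambda_H(U,M\cup P)$ strictly increases. There are two possibilities. If $\lambda_H(U,M)$ increases as well, then $\Phi$ drops by at least $1$. Otherwise, we call the iteration {\em idle}. Since $W$ and $P$ have not changed, the iteration that follows an idle one executes Step~\ref{s:sigma}.

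\smallskip
We can now count. At most $2j$ iterations decrease $\Phi$, and at most $j$ iterations find a red $\sigma$. Every execution of Step~\ref{s:sigma} is of one of these two types, so there are at most $3j$ idle iterations. Therefore, the procedure terminates after reading at most $6j$ colors. The calls to \alg{Cover} read at most $4j$ further bits.

When the procedure returns, $I\subseteq U$ and no arc of $H$ leaves $U$. By (b), and since every vertex of $R$ is reachable from $I$ in $D[R]$, we get $R\subseteq U$. As $U\cap P=\emptyset$, it follows that $R\cap S\subseteq W$. The other two claims are (c).\qed
\end{proof}

\subsection{A Procedure for a Ready Pair}\label{sec:finish}

Once $W$ is known, $R\setminus W$ contains no special vertex, and one more important cut suffices. Some of $R\setminus W$ may be reachable from $I$ only through $W$. Procedure \alg{Finish} therefore asks which arcs leaving $W$ lead back into $R$, and uses their heads as extra sources.

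\renewcommand{\thealgorithm}{}
\floatname{algorithm}{Procedure}
\begin{algorithm}[!ht]
\caption{\alg{Finish}($D,I,Q$)}
\begin{algorithmic}[1]
\STATE $W\Leftarrow$ \alg{FindSink}$(D,I)$.
\STATE\label{f:heads} read the color of the head of each arc in $\delta_D(W)$.
\STATE let $I'$ consist of $I\setminus W$ and the red heads.
\STATE $U\Leftarrow$ \alg{Cover}$(D-W,\ I',\ (S\cup(T\setminus Q))\setminus W)$.
\STATE {\bf return} $(W\cup U,\ \delta_D(W)\cup\delta_{D-W}(U))$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:finish}
Let $(R,I)$ be ready in $D$, and let $Q=R\cap T$. For some advice of at most $14x(R)+1$ bits, \alg{Finish}$(D,I,Q)$ returns a piece of $D$ that covers $R$.
\end{lemma}

\begin{proof}
Let $W$ be as in Lemma~\ref{lem:findsink}. In Step~\ref{f:heads}, declare a head red iff it is in $R$. This takes at most $x(R)$ bits.

Every $v\in R\setminus W$ is reachable from $I'$ in $D[R\setminus W]$. Indeed, take a path from $I$ to $v$ in $D[R]$; if it meets $W$, keep only the part after its last vertex in $W$. Moreover, $R\setminus W$ contains $I'$, is disjoint from $S\cup(T\setminus Q)$, and is closed in $D-W$. By Lemma~\ref{lem:cover}, at most $3x(R)+1$ bits make \alg{Cover} return a set $U\supseteq R\setminus W$, disjoint from $S\cup(T\setminus Q)$, with $d_{D-W}(U)\leq x(R\setminus W)$.

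Let $(V',Y)$ be the output. Then $R\subseteq V'$, $V'\cap T=Q$, and
\[
|Y|\leq d_D(W)+x(R\setminus W)\leq x(R).
\]
The arcs of $Y$ are soft, and they include $\delta_D(V')$. Suppose that $D[V']-Y$ has an $S$-cycle. Since $U\cap S=\emptyset$, this cycle meets $W$. Since $\delta_D(W)\subseteq Y$, it lies inside $W$. It then contains no terminal, a contradiction. Thus, $(V',Y)$ is a piece that covers $R$. The number of bits is at most $10x(R)+x(R)+3x(R)+1$.\qed
\end{proof}

\section{Solving {\sc DSFVS} in Time $O^*(2^{O(k\log^* k)})$}\label{sec:all}

Lemma~\ref{lem:finish} already leads to an $O^*(k^{O(k)})$ time algorithm: guess how the terminals are grouped and ordered by the strongly connected components of $D_0-X$, and remove the groups from last to first. Naming a terminal, however, costs $\log k$ bits, and we now avoid most of this cost. Section~\ref{sec:learn} shows how to learn all the terminals reachable from a seed at a constant cost per terminal and solution arc. Section~\ref{sec:solve} applies this recursively, and Section~\ref{sec:alg} gives the algorithm.

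Define the {\em size} of a vertex set $R$ as $w(R)=|R\cap T|+x(R)$. It is additive over disjoint sets, and is at most $2k+1$.

\subsection{Learning a Set of Terminals from a Seed}\label{sec:learn}

\renewcommand{\thealgorithm}{}
\floatname{algorithm}{Procedure}
\begin{algorithm}[!ht]
\caption{\alg{Learn}($D,t$)}
\begin{algorithmic}[1]
\STATE obtain $H$ from $D$ by adding a vertex $z$, and a soft arc from each terminal to $z$.
\STATE $U\Leftarrow$ \alg{Cover}$(H,\{t\},\{z\})$.
\STATE read the color of each terminal in $U$, and {\bf return} the set of red ones.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:learn}
Let $t$ be a terminal of $D$, and let $R=\reach_D(\{t\})$. For some advice of at most $4w(R)+1$ bits, \alg{Learn}$(D,t)$ returns $R\cap T$.
\end{lemma}

\begin{proof}
We have $d_H(R)=d_D(R)+|R\cap T|\leq w(R)$. By Lemma~\ref{lem:cover}, at most $3w(R)+1$ bits yield a set $U\supseteq R$ with $z\notin U$ and $d_H(U)\leq w(R)$. Each terminal in $U$ contributes an arc to $\delta_H(U)$, so $|U\cap T|\leq w(R)$. Declare a terminal red iff it is in $R$.\qed
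\end{proof}

\subsection{A Procedure for {\sc Compression}}\label{sec:solve}

A nonempty set $A$ of terminals is a {\em block} of $D$ if $\reach_D(A)\cap T=A$. Procedure \alg{Solve} (see the pseudocode below) covers $\reach_D(A)$ for a block $A$. It sets aside a subset $Q\subseteq A$, and splits the rest of $A$ into smaller blocks, each learned from a seed and covered recursively. A seed is either named by the advice, or is just the first available terminal. At the end, \alg{Finish} covers whatever remains of $\reach_D(A)$. This last step is needed even if $Q=\emptyset$, because it ensures that no solution arc is charged again by a later block.

\renewcommand{\thealgorithm}{}
\floatname{algorithm}{Procedure}
\begin{algorithm}[!ht]
\caption{\alg{Solve}($D,A$)}
\begin{algorithmic}[1]
\STATE read a subset $Q\subseteq A$, using $|A|$ bits, and let $(V',Y)\Leftarrow(\emptyset,\emptyset)$.
\WHILE{$A\setminus(Q\cup V')\neq\emptyset$}
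  \STATE read one bit. According to its value, either let $t$ be the first terminal of $A\setminus(Q\cup V')$, or read the position of $t$ in $A$, using $\lceil\log|A|\rceil$ bits.
  \STATE $A'\Leftarrow$ \alg{Learn}$(D-V',t)$.
  \STATE $(V'',Y'')\Leftarrow$ \alg{Solve}$(D-V',A')$.
  \STATE $(V',Y)\Leftarrow(V'\cup V'',Y\cup Y'')$.
\ENDWHILE
\STATE\label{v:heads} read the color of the head of each arc in $\delta_D(V')$.
\STATE let $I$ consist of $Q$ and the red heads.
\STATE $(V'',Y'')\Leftarrow$ \alg{Finish}$(D-V',I,Q)$.
\STATE {\bf return} $(V'\cup V'',Y\cup Y'')$.
\end{algorithmic}
\end{algorithm}

We now specify the {\em intended advice} for a call \alg{Solve}$(D,A)$, where $A$ is a block. The calls to \alg{Learn} and \alg{Finish} get the advice of Lemmas~\ref{lem:learn} and~\ref{lem:finish}. In Step~\ref{v:heads}, a head is red iff it is in $\reach_D(A)$. It remains to specify $Q$ and the seeds. Each call is either {\em open} or {\em rooted} at a terminal, and the initial call is open.

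\begin{itemize}
\item {\em Open call.} Let $Q=\emptyset$ and $h=\max\{1,\lceil\log|A|\rceil\}$. In an iteration of the loop, say that $t\in A\setminus V'$ is {\em heavy} if it reaches at least $h$ terminals in $(D-V')-X$. If there is a heavy terminal, the advice names a heavy terminal $t$ that reaches the fewest terminals, and the recursive call is rooted at $t$. Otherwise, the first terminal is used, and the recursive call is open.
\item {\em Call rooted at $t$.} Here $A=\reach_D(\{t\})\cap T$. Let $Q$ be the set of terminals in the strongly connected component of $t$ in $D-X$. Every iteration uses the first terminal, and all the recursive calls are open.
\end{itemize}

We first prove that the procedure is correct.

\begin{lemma}\label{lem:solvecor}
Let $A$ be a block of $D$, and let $R=\reach_D(A)$. With the intended advice, \alg{Solve}$(D,A)$ returns a piece of $D$ that covers $R$. Moreover, let $R_1,\ldots,R_q$ be the corresponding sets of its recursive calls, and let $R^*=R\setminus V'$, where $V'$ is taken at the end of the loop. Then $R_1,\ldots,R_q,R^*$ are disjoint subsets of $R$.
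\end{lemma}

\begin{proof}
We use induction on $|A|$, treating rooted calls before open calls of the same cardinality. Consider the $i$-th iteration. Let $t_i$ be its seed, $R_i=\reach_{D-V'}(\{t_i\})$ and $A_i=R_i\cap T$. By Lemma~\ref{lem:learn}, the recursive call receives $A_i$, which is a block of $D-V'$ with $\reach_{D-V'}(A_i)=R_i$. Since $t_i\in A$, we have $R_i\subseteq R\setminus V'$ and $A_i\subseteq A$.

We claim that $A_i\cap Q=\emptyset$. This is trivial in an open call. In a call rooted at $t$, the terminal $t_i\notin Q$ is reachable from $t$ in $D-X$. If it reached $Q$, it would belong to $Q$.

The induction hypothesis applies to the recursive call. Indeed, a child of a rooted call has $|A_i|<|A|$, as $Q\neq\emptyset$. An open child of an open call has $|A_i|<h\leq|A|$, and a rooted child of an open call has $|A_i|\leq|A|$. So the recursive call returns a piece that covers $R_i$. In particular, $R_i$ is added to $V'$, and the terminals added to $V'$ are exactly those of $A_i$, which include $t_i$.

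Consequently, the loop terminates, and $R_1,\ldots,R_q,R^*$ are disjoint subsets of $R$. By Lemma~\ref{lem:pieces}, $(V',Y)$ is then a piece of $D$, with
\[
V'\cap T=A\setminus Q\qquad\mbox{and}\qquad |Y|\leq\sum_{i=1}^q x(R_i).
\]
It follows that $R^*\cap T=Q$. We verify that $(R^*,I)$ is ready in $D-V'$.
\begin{enumerate}
\item The set $R^*$ is closed in $D-V'$, since $R$ is closed in $D$.
\item Clearly $I\subseteq R^*$. For $v\in R^*$, take a path from $A$ to $v$ in $D[R]$. If it avoids $V'$, it starts in $Q$. Otherwise, the part after its last vertex in $V'$ starts at a red head. In both cases, $v$ is reachable from $I$ in $D[R^*]$.
\item Suppose that $\sigma\in R^*\cap S$ reaches a terminal in $(D-V')-X$. Since $R^*$ is closed, this terminal is in $Q$. Thus $Q\neq\emptyset$, and the call is rooted at some terminal $t$. In $D-X$, $t$ reaches $\sigma$ because $\sigma\in R$, and $\sigma$ reaches $t$ through $Q$. As $\sigma\neq t$, the vertex $\sigma$ lies on a cycle of $D-X$. This contradicts the fact that $X$ is a solution.
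\end{enumerate}
By Lemma~\ref{lem:finish}, \alg{Finish} returns a piece of $D-V'$ that covers $R^*$. By Lemma~\ref{lem:pieces}, the output is a piece of $D$. Its vertex set contains $R$ and meets $T$ exactly in $A$, and it has at most $\sum_i x(R_i)+x(R^*)\leq x(R)$ arcs.\qed
\end{proof}

Next, we bound the length of the advice. Let $b(k)=32(2k+1)(\log^*(k+1)+1)$.

\begin{lemma}\label{lem:solvebits}
The intended advice for \alg{Solve}$(D_0,T)$ has at most $b(k)$ bits.
\end{lemma}

\begin{proof}
We first show that a call reads at most $16w(R)$ bits, not counting the bits read by its recursive calls. We use the notation of Lemma~\ref{lem:solvecor}.

A seed $t_i$ is named only in an open call, and only when it is heavy. In that case, naming it takes $\lceil\log|A|\rceil\leq h\leq|A_i|\leq w(R_i)$ bits. Since $w(R_i)\geq 1$, the $i$-th iteration reads at most $1+w(R_i)+(4w(R_i)+1)\leq 7w(R_i)$ bits. Reading $Q$ and executing Step~\ref{v:heads} take at most $|A|+x(R)=w(R)$ bits together. By Lemma~\ref{lem:finish}, \alg{Finish} reads at most $14x(R^*)+1$ bits. The sets $R_i$ and $R^*$ are disjoint subsets of $R$, so the total is at most
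\[
w(R)+7\sum_{i=1}^q w(R_i)+14x(R^*)+1\ \leq\ 16w(R).
\]
By Lemma~\ref{lem:solvecor}, the sets $R$ of the calls at any one depth of the recursion are disjoint. Hence, each depth accounts for at most $16(2k+1)$ bits.

It remains to bound the depth. Consider an open call with $|A|=N$ and threshold $h$. Each of its open children has fewer than $h$ terminals, since its seed was not heavy. Now consider a child rooted at $t$, with input $(D',A')$ and set-aside subset $Q'$. In $D'-X$, a terminal of $A'\setminus Q'$ reaches only terminals of $A'$, and does not reach $t$. It therefore reaches fewer terminals than $t$, and by the choice of $t$ it reaches fewer than $h$. Deleting vertices cannot increase this number. So each child of the rooted call is open, and also has fewer than $h$ terminals.

Thus, on any path down the recursion tree, the next open call after one with $N$ terminals comes within two steps, and has $N'$ terminals, where $1\leq N'\leq h-1$. This forces $N\geq 3$ and $N'<\log N$, and so $\log^* N'\leq\log^* N-1$. The path therefore has at most $\log^*|T|+1$ open calls, and at most as many rooted calls. Since $|T|\leq k+1$, the lemma follows.\qed
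\end{proof}

\subsection{An Algorithm for {\sc DSFVS}}\label{sec:alg}

Let $(G,S,k)$ be an instance of {\sc DSFVS}, where $V=\{v_1,\ldots,v_n\}$. Replace each vertex $v$ by two vertices $v^-$ and $v^+$, joined by a soft arc $e_v=(v^-,v^+)$. Replace each arc $(u,v)$ of $G$ by a hard arc $(u^+,v^-)$, and let $S^-=\{v^-:v\in S\}$. A set $F\subseteq V$ meets all the $S$-cycles of $G$ iff $\{e_v:v\in F\}$ meets all the $S^-$-cycles of the new digraph. For $0\leq i\leq n$, let $G_i$ be the new digraph without the arcs $e_{v_{i+1}},\ldots,e_{v_n}$. The digraph $G_0$ is acyclic.

Algorithm \alg{DSFVSAlg} (see the pseudocode below) computes a solution for each $G_i$ in turn. A run of \alg{Solve} is {\em aborted} if it exhausts the advice, if \alg{Cover} reads a value $j>2k+1$, or if one of its steps cannot be carried out.

\renewcommand{\thealgorithm}{1}
\floatname{algorithm}{Algorithm}
\begin{algorithm}[!ht]
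\caption{\alg{DSFVSAlg}($G,S,k$)}
\begin{algorithmic}[1]
\STATE $Y_0\Leftarrow\emptyset$.
\FOR{$i=1,2,\ldots,n$}
  \STATE let $T$ be the set of heads of the arcs in $Y_{i-1}\cup\{e_{v_i}\}$.
  \STATE run \alg{Solve}$(G_i,T)$, with special vertices $S^-$, on each advice string of $b(k)$ bits.
  \IF{some run returns a pair $(V',Y)$, where $Y$ consists of at most $k$ soft arcs and $G_i-Y$ has no $S^-$-cycle}
    \STATE $Y_i\Leftarrow Y$.
  \ELSE
    \STATE {\bf reject}.
  \ENDIF
\ENDFOR
\STATE {\bf accept}, and {\bf return} $\{v: e_v\in Y_n\}$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:main}
Algorithm \alg{DSFVSAlg} solves {\sc DSFVS} in time $O^*(2^{O(k\log^* k)})$.
\end{theorem}

\begin{proof}
Each set $Y_i$ is verified directly, so the algorithm accepts only yes-instances. Conversely, suppose that the input is a yes-instance, and consider iteration $i$. Every $S^-$-cycle of $G_i$ uses an arc of $Y_{i-1}\cup\{e_{v_i}\}$, and hence meets $T$. Also, $1\leq|T|\leq k+1$, and $T\cap S^-=\emptyset$ because every terminal has the form $v^+$. Thus, $(G_i,S^-,T,k)$ is an instance of {\sc Compression}. It has a solution $X$, since $G_i$ is a subgraph of $G_n$.

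The set $T$ is a block of $G_i$. By Lemmas~\ref{lem:solvecor} and~\ref{lem:solvebits}, some advice string of $b(k)$ bits makes \alg{Solve} return a piece $(V',Y)$ that covers $\reach_{G_i}(T)$. This run is not aborted, because every value $j$ that it reads is at most $|T|+|X|\leq 2k+1$. We have $T\subseteq V'$ and $|Y|\leq|X|\leq k$. By Lemma~\ref{lem:pieces}, $G_i-Y$ has no $S^-$-cycle. So the algorithm does not reject.

In any run, each call to \alg{Solve} reads a bit, and so does each iteration of a loop, except for the last iteration of \alg{FindSink}. Hence, a run makes $O(b(k))$ calls and iterations. Each of them consists of polynomially many minimum cut computations and a constant number of calls to \alg{Cover}, and a call to \alg{Cover} takes time $O^*(4^{2k+1})$. There are at most $n2^{b(k)}$ runs, and $b(k)=O(k\log^* k)$.\qed
\end{proof}

The variant in which arcs rather than vertices are special reduces to {\sc DSFVS}: subdivide each special arc, and make the new vertex special. The variant in which arcs are both special and deleted reduces to {\sc DSFVS} on the line digraph. Neither reduction changes $k$, so we also obtain the following.

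\begin{corollary}
{\sc DSFVS} with special arcs, and {\sc Directed Subset Feedback Arc Set}, can be solved in time $O^*(2^{O(k\log^* k)})$.
\end{corollary}

\end{document}
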